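\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thmAnn}{Theorem A}
\newtheorem*{thmBnn}{Theorem B}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\mat}[4]{\begin{pmatrix} #1&#2\\#3&#4\end{pmatrix}}
\newcommand{\textmat}[4]{\left(\begin{smallmatrix} #1&#2\\#3&#4\end{smallmatrix}\right)}
\allowdisplaybreaks

\begin{document}

\title[Lower bounds for resonances]{Lower bounds for the resonances of Hecke triangle surfaces and other hyperbolic surfaces of infinite area}
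\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every geometrically finite hyperbolic surface of infinite area with a cusp, and almost every Hecke triangle surface of infinite area, has $\Omega(T\log T)$ resonances up to height $T$ in each half plane $\Rea s>1/4-\eps$. For Hecke triangle surfaces of large cusp width, $1/4$ is asymptotically the value $\delta/2$ predicted by Jakobson and Naud. We also show that almost every surface, with or without cusps, has $\Omega(T^2)$ resonances in each sector around the critical line, which is the largest possible order. Here ``almost every'' refers to the finite-dimensional Teichm\"uller space, so the curvature is always $-1$. The proofs use complex deformations of the surface which damp the dynamics, together with subharmonicity in the deformation parameter.
\end{abstract}
\maketitle

\section{Introduction}

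On a geometrically finite hyperbolic surface $X=\Gamma\backslash\h$ of infinite area, the role of the Laplace eigenvalues is taken by the resonances. Away from the real axis these are the zeros of the Selberg zeta function. Let $\delta$ be the Hausdorff dimension of the limit set of $\Gamma$, let $N_X(\sigma,T)$ be the number of resonances with $\Rea s>\sigma$ and $0<\Ima s\le T$, and set
\[
 G(X):=\inf\{\sigma \mid N_X(\sigma,T) \text{ is bounded as } T\to\infty\}.
\]
Two conjectures, both formulated for convex cocompact surfaces, guide the subject. The fractal Weyl law \cite{LSZ,GLZ} predicts that $N_X(\sigma,T)\asymp T^{1+\delta}$ for sufficiently negative $\sigma$. The conjecture of Jakobson and Naud \cite{JN12} predicts that $G(X)=\delta/2$.

Much of the progress concerns upper bounds. The bound $O(T^{1+\delta})$ for convex cocompact surfaces is due to Zworski \cite{Zw}, and was reproved with transfer operators in \cite{GLZ}. Pohl \cite{Pohl} gave the first transfer operator approach to surfaces having both a cusp and a funnel, the Hecke triangle surfaces $X_\lambda$ of cusp width $\lambda>2$, and proposed to use it for the study of their resonances. Naud, Pohl and Soares \cite{NPS} then obtained the bound $O(T^{1+\delta+\eps})$ for these surfaces.

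Far less is known about the existence of resonances near the critical line $\Rea s=1/2$. Guillop\'e and Zworski \cite{GZ95,GZ97} proved that a disc of radius $T$ contains $\asymp T^2$ resonances, but this does not say where they lie. In strips, they proved that the counting function is not $O(T^{1-\eps})$ if the width of the strip is of order $1/\eps$ \cite{GZ99}. Jakobson and Naud \cite{JN10} found local clusters of resonances in logarithmic neighborhoods of the critical line. For convex cocompact surfaces they showed \cite{JN12} that $G(X)\ge\delta(1-2\delta)/2$ if $\delta\le 1/2$, and that $G(X)\ge\delta/2-1/4$ if $\delta>1/2$ and $\Gamma$ lies in an arithmetic group. A cusp forces $\delta>1/2$. In this range the first expression is negative and the second is less than $1/4$.

In this article we prove stronger lower bounds for almost all surfaces. Let $\mc T$ be the Teichm\"uller space of a non-elementary, geometrically finite hyperbolic surface of infinite area. We allow cone points of order $2$, so that $\mc T=\{X_\lambda\mid\lambda>2\}$ is an example.

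\begin{thmAnn}
Suppose that the surfaces in $\mc T$ have at least one cusp. Then, for almost every $X\in\mc T$ and every $\sigma<1/4$,
\[
 \limsup_{T\to\infty}\frac{N_X(\sigma,T)}{T\log T}>0.
\]
In particular, $G(X)\ge 1/4$.
\end{thmAnn}

For Hecke triangle surfaces, $\delta\to 1/2$ as $\lambda\to\infty$ \cite{Soares}. Thus Theorem~A gives $G(X_\lambda)\ge\delta/2-o(1)$ for almost all large $\lambda$. For comparison, the zeros of the Riemann zeta function give the modular surface $\asymp T\log T$ resonances on the line $\Rea s=1/4$. Theorem~A shows that resonances of this density and at least this close to the critical line require neither arithmeticity nor finite area. To our knowledge it is the first superlinear lower bound in a strip outside the arithmetic setting.

The second result includes convex cocompact surfaces. Let $N_X^{\alpha,\eps}(T)$ be the number of resonances with $\Rea s>-\eps(\Ima s)^\alpha$ and $0<\Ima s\le T$.

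\begin{thmBnn}
Let $\alpha\in[0,1]$. For almost every $X\in\mc T$ and every $\eps>0$,
\[
 \limsup_{T\to\infty}\frac{N_X^{\alpha,\eps}(T)}{T^{1+\alpha}}>0,
 \quad\text{and, if $\alpha>0$,}\quad
 \liminf_{T\to\infty}\frac{N_X^{\alpha,\eps}(T)}{T^{1+\alpha}(\log T)^{-3}}>0.
\]
\end{thmBnn}

For $\alpha=1$ the order $T^2$ is optimal. Thus an arbitrarily narrow sector around the critical line contains, along a sequence of heights, a positive proportion of all resonances. For $\alpha=0$ we obtain a linear lower bound in each half plane $\Rea s>-\eps$. The two theorems do not prove either of the conjectures above, and they do not apply to any individually specified surface.

Both proofs move $X$ along a curve in $\mc T$ and let the parameter of the curve become complex. We choose the curve so that, on one side of the real axis, the imaginary part of the parameter acts as a damping. Under strong damping only a very simple part of the dynamics survives, and the zeros of the Selberg zeta function can be located. For Theorem~A this part consists of the deep cusp excursions (Section~\ref{sec:cusps}), and for Theorem~B of the boundary geodesics of the funnels (Section~\ref{sec:funnels}). Subharmonicity (Lemma~\ref{lem:sub}) then shows that, on average, removing the damping cannot move these zeros to the left.

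The use of a complex parameter to prove lower bounds goes back to Herman \cite{Herman}. It was introduced for resonances by Christiansen \cite{Chr}, and it has been applied to perturbations of hyperbolic metrics \cite{BCHP} and to expanding maps \cite{BN}. These applications concern the growth of global counting functions. Lemma~\ref{lem:sub} is a variant of Vesentini's theorem on the spectral radius \cite{Ves}. The transfer operators of Section~\ref{sec:systems} follow \cite{Mayer,Pohl,NPS}, and the curves used for Theorem~B are Thurston's stretch lines \cite{Thurston}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Hyperbolic surfaces}
Throughout, $\Gamma$ is a non-elementary, finitely generated Fuchsian group of infinite covolume whose elliptic elements, if any, have order $2$. We call $X=\Gamma\backslash\h$ a surface. Its Teichm\"uller space $\mc T$ consists of the marked surfaces with the same configuration of cusps, funnels and cone points. The lengths of the funnels may vary. This space is a finite-dimensional real-analytic manifold, and null sets refer to its Lebesgue measure class.

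The Hecke triangle surface $X_\lambda$, $\lambda>2$, belongs to the group generated by $z\mapsto -1/z$ and $z\mapsto z+\lambda$.

\subsection{Selberg zeta function}
For $\Rea s>1$ the Selberg zeta function is given by the absolutely convergent series
\begin{equation}\label{eq:logZ}
 \log Z_X(s)=-\sum_{\gamma}\frac1{k(\gamma)}\,\frac{e^{-s\ell_\gamma}}{1-e^{-\ell_\gamma}}.
\end{equation}
Here $\gamma$ runs through the hyperbolic conjugacy classes of $\Gamma$, $\ell_\gamma$ is the translation length, and $\gamma$ is the $k(\gamma)$-th power of a primitive class. The function $Z_X$ extends meromorphically to $\C$ with only real poles. Its non-real zeros are the non-real resonances, including multiplicities \cite{BJP,DP}. The number of resonances in a disc of radius $T$ is $O(T^2)$ \cite{GZ95,DFP}.

We write $s=\sigma+it$ and $\ee(y)=e^{2\pi i y}$. The letters $c,C$ denote positive constants which depend only on $X$ and may change from line to line.

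\subsection{Zeros in holomorphic families}

\begin{lemma}\label{lem:sub}
Let $Q\subseteq\C$ be a closed rectangle and $D$ an open half disc with diameter $I\subseteq\R$. On a neighborhood of $Q\times\overline D$, let $F$ be holomorphic and let $h$ be the real part of a holomorphic function. Let $M>0$, $\beta\in(0,1]$, $N\in\N$ and $\tau_1\in D$. Suppose that
\begin{enumerate}[{\rm (i)}]
\item $F(\cdot,\tau)\not\equiv0$ for each $\tau\in\overline D$,
\item $h\le M$ at the zeros of $F$ in $Q\times\overline D$, and $h<0$ at those in $\partial Q\times\overline D$,
\item $F(\cdot,\tau_1)$ has at least $N$ zeros in $Q$ at which $h\ge\beta M$.
\end{enumerate}
Then the set of $\tau\in I$ for which $F(\cdot,\tau)$ has at most $\beta N/2$ zeros in $Q$ with $h>0$ has harmonic measure, in $D$ at $\tau_1$, at most
\[
 \omega_\beta:=\frac{2-2\beta}{2-\beta}<1.
\]
\end{lemma}

\begin{proof}
Let $V(\tau)$ be the maximum of $\sum_j h(s_j,\tau)$ over all collections of at most $N$ zeros $s_j\in Q$ of $F(\cdot,\tau)$, counted with multiplicity. The empty collection is allowed.

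Fix $\tau_*\in\overline D$. For $\tau$ near $\tau_*$, the zeros which arise from zeros of $F(\cdot,\tau_*)$ on $\partial Q$ have $h<0$ and do not affect $V$. The other zeros in $Q$ are the roots of finitely many Weierstrass polynomials. Hence $V$ is continuous on $\overline D$. Outside a discrete subset of $D$ these roots are locally holomorphic in $\tau$, so that $V$ is locally a maximum of finitely many harmonic functions. Isolated points are removable for continuous subharmonic functions. Thus $V$ is subharmonic on $D$.

If $\omega$ is the harmonic measure in question, then
\[
 \beta MN\le V(\tau_1)\le\omega\,\beta MN/2+(1-\omega)MN.
\]
This gives $\omega\le\omega_\beta$.
\end{proof}

\section{Symbolic dynamics and transfer operators}\label{sec:systems}

\subsection{Symbolic dynamics}
Suppose that $X$ has a cusp. We slit $X$ from each cone point to a funnel, cut the result into a punctured disc along arcs with both ends in funnels, and separate the punctures by further arcs of this kind. We choose all cuts disjoint and with distinct endpoints at infinity. Their lifts to $\h$ have unlinked pairs of endpoints, so we may take the cuts to be geodesic. Each of the resulting pieces contains exactly one cusp.

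Let $\mc A$ be the finite set of sides of the pieces. We write $a\sim b$ if the sides $a$ and $b$ bound the same piece, and $\bar a$ for the side glued to $a$. A slit is a single side with $\bar a=a$.

Normalize the cusp of each piece to be $\infty$, with stabilizer generated by $z\mapsto z+1$. The piece is then covered by the complement in $\h$ of the half discs over a periodic family of pairwise disjoint closed intervals
\[
 x_a+n+[-l_a,r_a],\qquad n\in\Z,
\]
where $a$ runs through its sides. We take $x_a$ to be the point which the gluing map of $a$ sends to $\infty$. In the coordinates centered at $x_a$ and $x_{\bar a}$, the gluing map is $x\mapsto-\rho_a/x$, and
\begin{equation}\label{eq:rho}
 l_a,r_a>0,\qquad \rho_a=\rho_{\bar a}=r_al_{\bar a}=l_ar_{\bar a}.
\end{equation}

The numbers $\rho_a$, together with the numbers $x_a$ modulo a common shift in each piece, are real-analytic local coordinates on $\mc T$. Indeed, they are read off analytically from the parabolic elements of $\Gamma$, and they determine generators of $\Gamma$. Moreover all nearby values occur, since \eqref{eq:rho} can be restored by changing the $r_a$.

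Let $D_a$ be the open disc with diameter $(-l_a,r_a)$. For $b\sim a$ and $0\ne d\in x_a-x_b+\Z$ we define the \emph{branch}
\[
 g\colon D_a\to D_{\bar b},\qquad g(x)=-\frac{\rho_b}{x+d}.
\]
The images of all branches lie in fixed compact subsets of the discs.

The group $\Gamma$ acts on the tree dual to the lifted cuts. The vertex stabilizers are the cusp groups, and the oriented edges have trivial stabilizers. An element which fixes a vertex or inverts an edge is trivial, parabolic or elliptic. Every other element translates along an axis in the tree, and the branches record the steps along this axis. Hence the conjugacy classes of these elements correspond bijectively to the cyclic sequences of composable branches, and primitive classes correspond to primitive sequences. The composition along such a sequence maps a disc strictly into itself. Thus the class $\gamma$ is hyperbolic, and the derivative at the fixed point is $e^{-\ell_\gamma}$.

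\subsection{Transfer operators}
Let $\mc B$ be the Banach space of vectors $f=(f_a)_{a\in\mc A}$ of bounded holomorphic functions $f_a\colon D_a\to\C$. For $\tau\in\C$ near $0$ we put $\lambda=e^\tau$ and
\begin{equation}\label{eq:L}
 (\mc L_{s,\tau}f)_a(x):=\sum_{b\sim a}\ \sum_{0\ne d\in x_a-x_b+\Z}
 \rho_b^s\,\big(\pm(x+\lambda d)\big)^{-2s}\,f_{\bar b}\Big(-\frac{\rho_b}{x+\lambda d}\Big).
\end{equation}
Here $\pm$ is the sign of $d$ and powers are principal. For real $\tau$, rescaling $x$ by $\lambda$ shows that this operator belongs to the surface $X^\tau$ with coordinates $(x_a,e^{-2\tau}\rho_a)$. A Hecke triangle surface has a single side, and $X^\tau$ arises by multiplying its cusp width by $e^\tau$. In this case \eqref{eq:L} is the operator used in \cite{NPS}.

\begin{prop}\label{prop:det}
\begin{enumerate}[{\rm (i)}]
\item The family $\mc L_{s,\tau}$ extends from $\Rea s>1/2$ to a holomorphic family of nuclear operators of order $0$ on $\mc B$, for $s\in\C\setminus\R$ and $\tau$ near $0$. For real $\tau$, its determinant $Z(s,\tau):=\det(1-\mc L_{s,\tau})$ equals $Z_{X^\tau}(s)$.
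\item Whether or not there are cusps, each point of $\mc T$ has a neighborhood $U$ in the complexification of $\mc T$ such that $(s,X)\mapsto Z_X(s)$ extends holomorphically to $(\C\setminus\R)\times U$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the argument of Ruelle and Mayer \cite{Ruelle,Mayer}, as used in \cite{Pohl}. For $\Rea s>1/2$ the weights are summable and the branches have images in fixed compact sets. So $\mc L_{s,\tau}$ is nuclear of order $0$. For real $\tau$, the trace of $\mc L_{s,\tau}^m$ is the sum of $e^{-s\ell}/(1-e^{-\ell})$ over the closed sequences of $m$ branches. Comparison with \eqref{eq:logZ} gives the determinant identity.

Split $f_{\bar b}$ into its Taylor polynomial of degree $<j$ at $0$ and a remainder. The remainder contributes a nuclear operator for $\Rea s>(1-j)/2$. The polynomial contributes an operator of finite rank given by Hurwitz zeta functions, whose poles are real. This proves (i).

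The argument is unchanged, with the same discs, if $x_a$ and $\rho_a$ vary in a small complex neighborhood. This proves (ii) if there is a cusp. If there is none, we cut $X$ into a single disc. The side pairings then give a transfer operator with finitely many branches, as in \cite{GLZ}. It depends holomorphically on $s\in\C$ and on the side pairings.
\end{proof}

\section{Widening the cusps}\label{sec:cusps}

In this section $X$ has a cusp. We fix $R\ge1$, let $T\to\infty$, and consider
\begin{equation}\label{eq:range}
 |\sigma|\le2R,\qquad |t-T|\le T/2,\qquad |\tau|\le R\,\frac{\log T}{T},\qquad \Ima\tau\le0.
\end{equation}
The strength of the damping is measured by
\[
 \kappa:=-\frac{t\Ima\tau}{\log T}\in[0,3R/2].
\]
Note that $|\lambda^{-2s}|\asymp T^{-2\kappa}$. Implied constants may depend on $R$, but the constants $c,C,\sigma_0,\sigma_1,\kappa_1$ do not.

\subsection{A weighted norm}
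For $x\in D_a$ let
\[
 W_a(x):=\max\{\arg(l_a+x),\ \arg(r_a-x)\}.
\]
Then $c|\Ima x|\le W_a(x)\le\pi/2$ on $D_a$, and $W_a(x)\le C|\Ima x|$ near $0$. We endow $\mc B$ with the equivalent norm
\[
 \|f\|:=\max_{a}\sup_{x\in D_a}|f_a(x)|\,e^{-2tW_a(x)}.
\]
In this norm every branch is damped.

\begin{lemma}\label{lem:branch}
Let $g(x)=-\rho_b/(x+\lambda d)$. The corresponding term of \eqref{eq:L} has absolute value at most
\[
 2\,|g'(x)|^\sigma\;T^{-2\kappa|d|/(|d|+C)}\,e^{2tW_a(x)}\,\|f\|.
\]
\end{lemma}

\begin{proof}
Suppose $d>0$. The other case is its mirror image. Put $y=x+\lambda d$. By \eqref{eq:rho},
\[
 l_{\bar b}+g(x)=l_{\bar b}\,\frac{y-r_b}{y},\qquad r_{\bar b}-g(x)=r_{\bar b}\,\frac{y+l_b}{y}.
\]
Since $|\rho_b^sy^{-2s}|=|g'(x)|^\sigma e^{2t\arg y}$, the term is bounded by
\[
 |g'(x)|^\sigma\,\|f\|\max_{p\in\{r_b,-l_b\}}e^{2t\arg(y-p)}.
\]
We have
\[
 (l_a+r_a)(y-p)=(\lambda d+r_a-p)(l_a+x)+(\lambda d-l_a-p)(r_a-x).
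\]
Both coefficients have the form $\lambda d+q$ with $q$ real and $|q|\le C$, and $d+q\ge c$ because the intervals are disjoint. Therefore
\[
 \arg(\lambda d+q)=\frac{d}{d+q}\Ima\tau+O(|\tau|^2)\le\frac{d}{d+C}\Ima\tau+O(|\tau|^2).
\]
The arguments of $l_a+x$ and $r_a-x$ differ by at most $\pi/2$. So the argument of $y-p$ lies between those of the two summands, and
\[
 \arg(y-p)\le W_a(x)+\frac{d}{d+C}\Ima\tau+O(|\tau|^2).
\]
The claim follows since $t|\tau|^2\to0$.
\end{proof}

\subsection{Deep cusp excursions}
Let $Y:=\lceil T^{7/8}\rceil$ and $K:=\lceil T^{1/8}\rceil$. We treat the branches with $|d|$ beyond $Y$ as in the approximate functional equation of the Riemann zeta function. Divergent sums and integrals are defined by analytic continuation in $s$ from $\Rea s>1/2$.

\begin{lemma}\label{lem:tail}
Let $\varphi$ be holomorphic near $\{|z|\le2/Y\}$ and satisfy $|\varphi(z)|\le e^{CT|\Ima z|}$ on this disc. Put
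\[
 H(u):=u^{-2s}\varphi(1/u),\qquad I_k(\varphi,s):=\int_Y^\infty H(u)\,\ee(-ku)\,du\qquad(k\in\Z).
\]
For bounded $\sigma$ and bounded $y\in\C$ we have $I_k(\varphi,s)\ll T(1+T^{-2\sigma})$ and
\[
 \sum_{n\ge Y}H(n+y)=\sum_{|k|\le K}\ee(ky)\,I_k(\varphi,s)+O\big(KY^{-2\sigma}e^{12K|\Ima y|}\big).
\]
\end{lemma}

\begin{proof}
For $\Rea u\ge Y/2$ we have
\begin{equation}\label{eq:H}
 |H(u)|\le|u|^{-2\sigma}\exp\big(4T|\Ima u|/\Rea u\big).
\end{equation}
This bounds the part of $I_k$ over $[Y,T]$. If $k\ne0$, we turn the remaining path into the vertical ray from $T$ on which $\ee(-ku)$ decays, and use $4<2\pi$. If $k=0$, we integrate the Taylor series of $\varphi$ term by term over $[T,\infty)$. Its $j$-th coefficient is $O((T/2)^j)$. In both cases the contribution is $O(T^{1-2\sigma})$.

Let $v_0=Y-1/2$. For $\Rea s>1/2$ the Abel--Plana formula reads
\[
 \sum_{n\ge Y}H(n+y)=\int_{v_0}^\infty H(v+y)\,dv+\sum_\pm\int_{v_0}^{v_0\pm i\infty}\frac{H(v+y)}{\ee(\mp v)-1}\,dv.
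\]
We split off the first $K$ terms of the geometric series of each kernel and rotate their paths to the real axis. The right hand side becomes
\[
 \sum_{|k|\le K}\ee(ky)\int_{v_0+y}^\infty H(u)\,\ee(-ku)\,du
 +\sum_\pm\int_{v_0}^{v_0\pm i\infty}\frac{H(v+y)\,\ee(\pm Kv)}{\ee(\mp v)-1}\,dv.
\]
This identity continues analytically in $s$. In the last two integrals the kernel is at most $e^{-2\pi(K+1)|\Ima v|}$, while the exponential in \eqref{eq:H} is at most $e^{5K(|\Ima v|+|\Ima y|)}$. So they are $O(Y^{-2\sigma}e^{5K|\Ima y|})$. In each of the other $2K+1$ terms, replacing the lower limit by $Y$ costs $O(Y^{-2\sigma}e^{(5+2\pi)K|\Ima y|})$.
\end{proof}

For $b\in\mc A$ and $|k|\le K$ we define $\psi_{b,k}\in\mc B$ and a functional $\mu_{b,k}$ on $\mc B$ by
\begin{align*}
 (\psi_{b,k})_a(x)&:=1_{a\sim b}\,\ee\big(k(x/\lambda+x_a-x_b)\big),\\
 \mu_{b,k}(f)&:=\rho_b^s\lambda^{-2s}\big(I_k(\varphi_+,s)+I_{-k}(\varphi_-,s)\big),
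 \qquad \varphi_\pm(z):=f_{\bar b}(\mp\rho_bz/\lambda).
\end{align*}
The identity
\begin{equation}\label{eq:decomp}
 \mc L_{s,\tau}f=\mc Ef+\sum_{b\in\mc A}\sum_{|k|\le K}\mu_{b,k}(f)\,\psi_{b,k}
\end{equation}
defines an operator $\mc E$, which is holomorphic in $s$.

\begin{lemma}\label{lem:decomp}
If $\kappa\ge1$, then $\|\psi_{b,k}\|\ll1$ and
\[
 \|\mu_{b,k}\|\ll T^{1-2\kappa}(1+T^{-2\sigma}),\qquad
 \|\mc E\|\ll T^{-c\kappa}+YT^{-2\kappa}(1+Y^{-2\sigma}).
\]
\end{lemma}

\begin{proof}
Write $d=x_a-x_b+n$ and $y=x/\lambda+x_a-x_b$, so that $x+\lambda d=\lambda(n+y)$. Since $K|\tau|\to0$ and $K=o(t)$, we have $e^{12K|\Ima y|}\ll e^{2tW_a(x)}$. This bounds $\psi_{b,k}$.

Since $T|\tau|/Y\to0$, the functions $\varphi_\pm$ satisfy the hypothesis of Lemma~\ref{lem:tail} up to a factor $O(\|f\|)$. This bounds $\mu_{b,k}$. We apply that lemma with $(\varphi_+,y)$ to the terms with $n\ge Y$, and with $(\varphi_-,-y)$ to those with $n\le-Y$. These terms give the double sum in \eqref{eq:decomp}, with an error of norm $O(KY^{-2\sigma}T^{-2\kappa})$.

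The terms with $|n|<Y$ are estimated by Lemma~\ref{lem:branch}. Those with $|d|\le\log T$ contribute $(\log T)^{O(1)}T^{-2c\kappa}\ll T^{-c\kappa}$. Each of the others contributes $O(|d|^{-2\sigma}T^{-2\kappa})$.
\end{proof}

\subsection{Zeros for complex cusp widths}

\begin{prop}\label{prop:free}
There is $\sigma_0\ge1$ such that, for every $R$ and all large $T$, each zero of $Z(s,\tau)$ in the range \eqref{eq:range} satisfies $\sigma<\sigma_0$ and $\sigma+\kappa<\sigma_0+1$.
\end{prop}

\begin{proof}
Let $g$ run through the compositions of $m$ branches. The Schwarz--Pick lemma gives $\sup|g'|\le Ce^{-cm}$, and the chain rule gives $\sum_g\sup|g'|\le C^m$. For $\sigma\ge1$, iterating Lemma~\ref{lem:branch} yields
\[
 \|\mc L_{s,\tau}^m\|\le(2C)^m(Ce^{-cm})^{\sigma-1}.
\]
So the spectral radius is less than $1$ if $\sigma\ge\sigma_0$ with $\sigma_0$ large.

If $\sigma<\sigma_0$ and $\sigma+\kappa\ge\sigma_0+1$, then $\kappa\ge1$ and $\sigma+\kappa\ge1$. In this case \eqref{eq:decomp} and Lemma~\ref{lem:decomp} give $\|\mc L_{s,\tau}\|\ll T^{-c}+K/T$, which tends to $0$.
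\end{proof}

From now on we assume:
\begin{equation}\label{eq:generic}
 \text{the minimum $\rho:=\min_a\rho_a$ is attained on only one pair $\{a_0,\bar a_0\}$.}
\end{equation}
This excludes a null set of $\mc T$, and it is preserved along the curve $X^\tau$. For Hecke triangle surfaces it always holds.

\begin{prop}\label{prop:chain}
There is $\kappa_1>0$ with the following property. Fix $R>\kappa_1$ and $\nu\in(0,1/4]$, and let $\tau_1:=-i\kappa_1(\log T)/T$. For large $T$, the function $Z(\cdot,\tau_1)$ has at least $\frac12\nu T\log T$ zeros with
\[
 |t-T|\le\nu T\qquad\text{and}\qquad \sigma+\kappa=\tfrac14+O(1/\log T).
\]
\end{prop}

\begin{proof}
Let $\chi(z)=2(2\pi)^{z-1}\Gamma(1-z)\sin(\pi z/2)$ be the factor in the functional equation of the Riemann zeta function, and put
\[
 \Theta(s):=\chi(2s)\,\rho^s\lambda^{-2s}.
\]
By Stirling's formula,
\begin{equation}\label{eq:stirling}
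 \log|\Theta|=\big(\tfrac12-2\sigma-2\kappa\big)\log T+O(1),\qquad \Theta'/\Theta=-2\log T+O(1).
\end{equation}

\emph{Reduction to a finite determinant.}
Suppose that $|\Theta(s)|\le1$ and $\sigma\le-\sigma_1$, where $\sigma_1\ge6$ is a large constant. Then $T^{-2\kappa}\ll T^{2\sigma-1/2}$ and $\kappa\ge\sigma_1$. Hence
\begin{equation}\label{eq:Ysmall}
 Y^{1-2\sigma}T^{-2\kappa}\ll T^{3/8+\sigma/4}\le T^{-1}.
\end{equation}
If $\sigma_1$ is large enough, Lemma~\ref{lem:decomp} gives $\|\mc E\|\ll T^{-1}$ and $\|\mu_{a,j}\|\ll T^{1/2}$. In particular $1-\mc E$ is invertible. By \eqref{eq:decomp}, $Z(s,\tau_1)$ vanishes if and only if $\Delta(s):=\det(1-\mc M)$ does, where
\[
 \mc M_{(a,j),(b,k)}:=\mu_{a,j}\big((1-\mc E)^{-1}\psi_{b,k}\big)=\mu_{a,j}(\psi_{b,k})+O(T^{-1/2}).
\]

\emph{The matrix entries.}
For $f=\psi_{b,k}$, the functions in the definition of $\mu_{a,j}(f)$ have the form $f_{\bar a}(0)+z\varphi_1(z)$ with $\varphi_1\ll K$ on $|z|\le2/Y$. By Lemma~\ref{lem:tail},
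\[
 I_{\pm j}(z\varphi_1,s)=I_{\pm j}(\varphi_1,s+\tfrac12)\ll KT^{-2\sigma}.
\]
The Mellin transform of the cosine, with the range $[0,Y]$ estimated trivially, gives
\[
 I_j(1,s)+I_{-j}(1,s)=1_{j\ne0}\,\chi(2s)|j|^{2s-1}+O(Y^{1-2\sigma}).
\]
With \eqref{eq:Ysmall} we obtain
\begin{equation}\label{eq:entries}
 \mc M_{(a,j),(b,k)}=\Theta\,(\rho_a/\rho)^s\,1_{j\ne0}|j|^{2s-1}\cdot1_{\bar a\sim b}\,\ee\big(k(x_{\bar a}-x_b)\big)+O(KT^{-1/2}).
\end{equation}

Consider the matrix norm $\sum_p\max_q|A_{pq}|$. By Hadamard's inequality, $\det(1-A)$ is bounded on the balls of this norm, uniformly in the size of $A$. By Cauchy's estimate it is also uniformly Lipschitz on them. In this norm the main term of \eqref{eq:entries} is $O(1)$, and the error is $O(K^2T^{-1/2})=o(1)$. The main term factors through $\C^{\mc A}$. Interchanging the two factors yields
\[
 \Delta(s)=\det\big(1-\Theta(s)B(s)\big)+o(1),
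\]
where
\[
 B(s)_{a,b}:=1_{\bar a\sim b}\,(\rho_b/\rho)^s\sum_{k\ne0}|k|^{2s-1}\ee\big(k(x_{\bar a}-x_b)\big).
\]

\emph{The zeros.}
As $\sigma\to-\infty$, only the terms with $k=\pm1$ and $b\in\{a_0,\bar a_0\}$ survive, by \eqref{eq:generic}. So $\det(1-zB(s))$ converges, uniformly in $t$ and in $|z|\le1$, to
\[
 P(z)=\begin{cases}1-2z&\text{if $\bar a_0=a_0$,}\\(1-2c_0z)^2-4z^2&\text{otherwise,}\end{cases}
\]
where $c_0=1_{\bar a_0\sim a_0}\cos 2\pi(x_{\bar a_0}-x_{a_0})$. In both cases $P$ has a root $z_0$ with $1/4\le|z_0|\le1/2$. Choose $r<1/8$ such that $P\ne0$ on the circle $|z-z_0|=r$. We enlarge $\sigma_1$ so that $|\det(1-zB(s))-P(z)|<|P(z)|/2$ on this circle whenever $\sigma\le-\sigma_1$. Then we set $\kappa_1:=2\sigma_1+2$.

At $\tau=\tau_1$ we have $\kappa=\kappa_1t/T$. By \eqref{eq:stirling}, the set $|\Theta|=|z_0|$ is a curve on which $\sigma+\kappa=1/4+O(1/\log T)$, and hence $-2R<\sigma<-\sigma_1-1/2$. Along this curve $\arg\Theta$ changes at the rate $(2+o(1))\log T$ per unit of $t$. So it contains $(2/\pi+o(1))\nu T\log T$ points with $\Theta=z_0$ and $|t-T|\le\nu T-1$. Again by \eqref{eq:stirling}, these points have disjoint neighborhoods of diameter $O(1/\log T)$ which $\Theta$ maps conformally onto $|z-z_0|<r$. By Rouch\'e's theorem, applied to $\Delta$ and $P\circ\Theta$, each of them contains a zero of $\Delta$.
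\end{proof}

\subsection{Proof of Theorem A}
In the coordinates $(x_a,\log\rho_a)$ the curves $X^\tau$, $\tau\in\R$, are parallel lines. Fix $\eps\in(0,1/4)$ and one such line which satisfies \eqref{eq:generic}. By Fubini's theorem it suffices to show that the set $E$ of real $\tau$ with
\begin{equation}\label{eq:few}
 N_{X^\tau}(\tfrac14-2\eps,T)=o(T\log T)
\end{equation}
is null. Suppose that it is not. By Egorov's theorem we may shrink $E$, keeping its measure positive, so that \eqref{eq:few} is uniform on $E$. After changing the base point $X$, we may assume that $0$ is a density point of $E$.

Put $M:=\sigma_0+2$ and $\beta:=\eps/(2M)$. Choose $R>\max(\kappa_1,\sigma_0)$ so large that the diameter of the lower half disc of radius $R$ has harmonic measure greater than $\omega_\beta$ at $-i\kappa_1$. We apply Lemma~\ref{lem:sub} to $F=Z$, the point $\tau_1$ of Proposition~\ref{prop:chain}, and
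\begin{gather*}
 D=\{|\tau|<R(\log T)/T,\ \Ima\tau<0\},\qquad Q=\{-2R\le\sigma\le\sigma_0,\ |t-T|\le T/2\},\\
 h(s,\tau)=\Rea\Big(s+\frac{s\tau}{\log T}-\frac14+\eps+8M\,\frac{(s-iT)^2}{T^2}\Big).
\end{gather*}
On $Q\times\overline D$ we have
\[
 h=\sigma+\kappa-\tfrac14+\eps-8M(t-T)^2/T^2+o(1).
\]
By Proposition~\ref{prop:free}, $h\le M$ at all zeros, $h<0$ at the zeros on the horizontal sides of $Q$, and there are no zeros on the right side. On the left side $h<0$, since $\kappa\le3R/2$. Proposition~\ref{prop:chain} with $\nu=(\eps/32M)^{1/2}$ provides $N\asymp T\log T$ zeros of $Z(\cdot,\tau_1)$ at which $h\ge\eps/2=\beta M$.

For real $\tau$, a zero with $h>0$ has $\sigma>1/4-2\eps$. For $\tau\in E$ and large $T$ there are fewer than $\beta N/2$ such zeros, by \eqref{eq:few}. So Lemma~\ref{lem:sub} bounds the harmonic measure of $E\cap I$ by $\omega_\beta$. But $0$ is a density point of $E$, and the pair $(D,\tau_1)$ is a rescaling of a fixed configuration. Hence this harmonic measure tends to that of the whole diameter, which exceeds $\omega_\beta$. This contradiction proves Theorem~A.\qed

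\section{Stretching the funnels}\label{sec:funnels}

In this section $X$ may or may not have cusps.

\subsection{Shear coordinates}
We use the following standard description of $\mc T$, see \cite{Fock} and, for cone points, \cite[Section~2]{CM}. The surface $X$ contains a finite trivalent ribbon graph, with a pendant edge ending at each cone point, whose faces correspond to the ends of $X$. Paths in this graph do not backtrack, except that they are reflected at cone points. A pendant edge which is run through in both directions counts as one edge.
\begin{enumerate}[{\rm (a)}]
\item The space $\mc T$ is parametrized real-analytically by the cone of real vectors $\theta=(\theta_e)$, indexed by the edges, whose sum around a face is zero for each cusp and positive for each funnel. For a funnel this sum is the length of its boundary geodesic.
\item The conjugacy classes $\gamma$ of infinite order correspond to the closed paths. If the path runs through $e_1,\dots,e_p$ and makes the turn $U_i$ after $e_i$, then
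\begin{equation}\label{eq:trace}
 2\cosh(\ell_\gamma/2)=\Tr\big(U_pE_p\cdots U_1E_1\big),\qquad E_i=\mat{e^{\theta_{e_i}/2}}00{e^{-\theta_{e_i}/2}}.
\end{equation}
Here $U_i=\textmat1101$ for a left turn and $U_i=\textmat1011$ for a right turn.
\end{enumerate}
The paths with only one kind of turn go around a face. They give the parabolic classes and the boundary geodesics of the funnels, in both directions. Every other closed path splits into an even number $m=m(\gamma)$ of maximal \emph{runs} of equal turns.

Let $X$ have coordinates $\theta$. We denote by $X(\xi)$ the surface with coordinates $\xi\theta$, and by $\ell_\gamma(\xi)$ its lengths. This curve is a stretch line of Thurston. Hecke triangle surfaces have a single nonzero coordinate, with $\lambda=2\cosh(\theta/2)$, so that they form one stretch line.

\subsection{Lengths along a stretch line}
Thurston's stretch maps \cite{Thurston} show that $\ell_\gamma(\xi)/\xi$ is non-increasing. We need a quantitative form of this fact.

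\begin{lemma}\label{lem:entropy}
If $\gamma$ has $m\ge2$ runs and $\xi\in[\frac12,\frac32]$, then $\ell_\gamma(\xi)-\xi\ell_\gamma'(\xi)\ge cm$.
\end{lemma}

\begin{proof}
Expanding \eqref{eq:trace}, the trace on $X(\xi)$ equals
\[
 S(\xi)=\sum_\omega\exp\Big(\frac\xi2\sum_i\omega_i\theta_{e_i}\Big).
\]
The sum is over the cyclic sequences $\omega\in\{\pm1\}^p$ with $\omega_i\le\omega_{i+1}$ if $U_i$ is a left turn, and $\omega_i\ge\omega_{i+1}$ otherwise. These are the monotone functions on a cyclic zigzag order with $m/2$ peaks and $m/2$ valleys. Let $\pi_\omega$ be the term of $\omega$ divided by $S$. Then
\[
 \log S-\xi S'/S=-\sum_\omega\pi_\omega\log\pi_\omega\ge-\log\max_\omega\pi_\omega.
\]

Fix $\omega$. At or below each peak there is a site whose sign can be changed without destroying monotonicity. If the peak has sign $-1$, we take the peak. Otherwise we take a minimal site of sign $+1$ at or below it. Using every second peak, we obtain $\lfloor m/4\rfloor$ pairwise non-adjacent sites, whose signs can be changed independently. Each change multiplies the term by at least $c$. So $\pi_\omega\le(1+c)^{-\lfloor m/4\rfloor}$.

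We apply the resulting lower bound for $\log S-\xi S'/S$ to $\gamma^k$, divide by $k$, and let $k\to\infty$.
\end{proof}

Each run follows the boundary of a face. If this face has $q$ sides, we write the length of the run as $nq+j$ with $n\ge0$ and $1\le j\le q$. The \emph{type} of the run consists of its first oriented edge, its kind of turn and $j$. There are finitely many types. Whether a sequence of runs forms a closed path depends only on their types.

For the $i$-th run of $\gamma$ we put
\begin{equation}\label{eq:y}
 y_i:=\begin{cases}e^{-n_i\xi L_i}&\text{if its face is a funnel, of boundary length $L_i$ on $X$,}\\ (n_i+1)^{-1}&\text{if its face is a cusp.}\end{cases}
\end{equation}
We write $\sum^{\mathrm f}$ and $\sum^{\mathrm c}$ for sums over the runs of these two kinds, and set
\[
 |\gamma|:=m+{\sum}^{\mathrm c}\log(n_i+1).
\]
Note that $|\gamma|$ does not depend on the numbers of windings around the funnels.

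\begin{lemma}\label{lem:runs}
There are complex neighborhoods $\mc U$ of $1$ and $\mc V$ of $[0,1]$ with the following property. For each closed sequence of $m$ types there are holomorphic functions $\Phi,\Lambda$ on $\mc U\times\mc V^m$ with
\[
 |\Phi|\le Cm,\qquad|\partial\Phi/\partial y_i|\le C,\qquad|\Lambda|\le e^{-cm},
\]
such that, for real $\xi\in\mc U$ and $y$ as in \eqref{eq:y}, we have $e^{-\ell_\gamma(\xi)}=\Lambda(\xi,y)$ and
\begin{equation}\label{eq:Psi}
 \frac{\ell_\gamma(\xi)}\xi={\sum}^{\mathrm f}n_iL_i+\Psi,\qquad
 \Psi:=\frac2\xi\Big(\Phi(\xi,y)+{\sum}^{\mathrm c}\log(n_i+1)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The matrix of a run of left turns is $P_0P^n$, where $P$ belongs to one circuit around the face and $P_0$ depends only on the type. For a funnel and for a cusp we have, respectively,
\[
 P^n=e^{n\xi L/2}\mat1{u(1-y)}0y,\qquad P^n=(n+1)\mat y{u(1-y)}0y.
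\]
Here $u$ is holomorphic near $\xi=1$ and positive for real $\xi$. Runs of right turns give the transposed shapes. We remove the scalar factors. Further we multiply the matrices of left runs from the left, and those of right runs from the right, by $\textmat0110$. This does not change the trace of the product. Each run now has a matrix $\textmat0dab$ whose entries are holomorphic in $\xi$ and affine in $y$. For real $\xi$ and $y\in[0,1]$ they satisfy $a,d\ge0$ and $b>0$.

Let $\Omega=\{\Rea z>-r,\ |z|<1/r\}$ with $r$ small. For $\xi=1$ and $y\in[0,1]$, we have $\Rea(az+b)\ge c$ on $\Omega$, and $z\mapsto d/(az+b)$ maps $\Omega$ into a fixed compact subset of $\Omega$. Both properties persist on a neighborhood of $\overline{\mc U}\times\overline{\mc V}$ if $\mc U$ and $\mc V$ are small. These maps therefore contract the hyperbolic metric of $\Omega$ uniformly. So the cyclic system
\[
 z_{i+1}=d_i/(a_iz_i+b_i),\qquad i\in\Z/m\Z,
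\]
has a unique solution in $\Omega^m$, and it is holomorphic in $(\xi,y)$. Differentiating the system gives $|\partial z_{i+j}/\partial y_i|\le Ce^{-cj}$ for $1\le j\le m$.

Put $\Phi:=\sum_i\log(a_iz_i+b_i)$, and let $\Lambda$ be the derivative of the composed map at its fixed point $z_1$. The stated bounds follow. The product of the matrices has the eigenvalues $e^\Phi$ and $\Lambda e^\Phi$, which gives the two identities.
\end{proof}

For $\xi$ in a small complex disc around $1$, all numbers \eqref{eq:y} lie in $\mc V$. Thus \eqref{eq:Psi} extends $\ell_\gamma$ holomorphically to this disc.

\begin{lemma}\label{lem:damp}
There is $\eps_0\in(0,1/2)$ such that for all $\gamma$ with $m\ge2$ runs, and all $\xi$ in the closure of $D:=\{|\xi-1|<\eps_0,\ \Ima\xi>0\}$,
\[
 \Ima\Psi\le-c\,|\gamma|\Ima\xi\qquad\text{and}\qquad\Rea\big(\ell_\gamma(\xi)/\xi\big)\ge\ell_\gamma(1)/2.
\]
\end{lemma}

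\begin{proof}
Insert \eqref{eq:y} and regard $\Phi$ and $\Psi$ as functions of $\xi$ alone. By Cauchy's estimates, $\Phi,\Phi'=O(m)$ and $\Psi',\Psi''=O(|\gamma|)$ on a fixed disc around $1$. For real $\xi$,
\[
 -\xi^2\Psi'=\ell_\gamma-\xi\ell_\gamma'\ge2{\sum}^{\mathrm c}\log(n_i+1)-Cm.
\]
A convex combination of this bound and Lemma~\ref{lem:entropy} gives $\Psi'\le-c|\gamma|$. Since $\Psi$ is real on the real axis, Taylor's formula yields the first claim.

In the same way, $\ell_\gamma(1)\ge cm$ and \eqref{eq:Psi} give $\ell_\gamma(1)\ge c|\gamma|$. The second claim now follows from $|\Psi(\xi)-\Psi(1)|\le C\eps_0|\gamma|$.
\end{proof}

\subsection{Zeros for complex stretch factors}
We put
\[
 F(w,\xi):=Z_{X(\xi)}(w/\xi).
\]
By Proposition~\ref{prop:det}(ii), after decreasing $\eps_0$, this function is holomorphic for $|\Rea w|<\Ima w$ and $\xi$ near $\overline D$.

\begin{prop}\label{prop:lattice}
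\begin{enumerate}[{\rm (i)}]
\item If $\xi\in\overline D$ and $4\le\Rea w<\Ima w$, then $F(w,\xi)\ne0$.
\item For each $\eta\in(0,\eps_0)$ there is $c_\eta\in(0,1/20)$ such that the following holds for large $T$. If $1/\log T\le\nu\le1/4$ and $T^{-1/2}\le B\le c_\eta T$, then $F(\cdot,1+i\eta)$ has at least $c\nu BT$ zeros with
\[
 -B\le\Rea w<4,\qquad|\Ima w-T|\le\nu T.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Separating the boundary geodesics in \eqref{eq:logZ} gives
\begin{equation}\label{eq:factor}
 F=F_0\,e^{-\Sigma},\qquad F_0:=\prod_{\text{funnels}}\ \prod_{j\ge0}\big(1-e^{-(w+j\xi)L}\big)^2,
\end{equation}
where $L$ is the boundary length on $X$, and
\begin{equation}\label{eq:Sigma}
 \Sigma:=\sum_{m\ge2}\frac1m\sum_{\text{types}}\ \sum_{n_1,\dots,n_m\ge0}\exp\Big(-w{\sum}^{\mathrm f}n_iL_i\Big)\frac{e^{-w\Psi}}{1-\Lambda}.
\end{equation}
Let $w$ be as in (i). By Lemma~\ref{lem:damp}, the term of $\gamma$ is $O(e^{-2\ell_\gamma(1)})$, uniformly for $\xi\in\overline D$. So both sides of \eqref{eq:factor} are holomorphic on $D$ and continuous on $\overline D$. They agree for real $\xi$, and hence on $\overline D$. This proves (i).

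Now let $\xi=1+i\eta$. We continue $\Sigma$ to the open set $\mc W$ of all $w$ with
\[
 -2c_\eta T<\Rea w<5,\qquad|\Ima w-T|<T/2
\]
whose distance from the zeros of $F_0$ exceeds $T^{-3}$.

Fix a small $r>0$, and choose $n_0$ with $e^{-n_0L}\le r/2$ for all funnels. Let $\varphi$ be bounded and holomorphic on $\mc V$, with Taylor coefficients $\varphi_j$ at $0$. For $\Rea w>0$,
\begin{equation}\label{eq:resum}
 \sum_{n\ge0}e^{-wnL}\varphi(e^{-n\xi L})=\sum_{n<n_0}e^{-wnL}\varphi(e^{-n\xi L})+\sum_{j\ge0}\varphi_j\,\frac{e^{-(w+j\xi)n_0L}}{1-e^{-(w+j\xi)L}}.
\end{equation}
We express $\varphi_j$ by Cauchy's formula on $|y|=r$. The right hand side is then the integral of $\varphi$ against a measure which is supported on this circle and the points $e^{-n\xi L}$, $n<n_0$. This measure is holomorphic in $w\in\mc W$. Its total variation is at most
\begin{equation}\label{eq:mass}
 C(n_0+T^3)\exp(2c_\eta Tn_0L).
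\end{equation}
In \eqref{eq:Sigma} we apply \eqref{eq:resum} successively to all funnel runs. Thus $e^{-w\Psi}/(1-\Lambda)$ is integrated against a product of these measures.

By Lemma~\ref{lem:damp}, $\Ima\Psi\le-c\eta|\gamma|$ at the points \eqref{eq:y}. Letting $n_i\to\infty$, the same bound holds if some of the funnel variables $y_i$ are $0$. Moving these variables to the circle $|y|=r$ changes $\Psi$ by at most $Crm$. If $r$ is a small multiple of $\eta$, we therefore have $\Ima\Psi\le-c\eta|\gamma|/2$ on the support of the product measure. Also $|\Psi|\le C|\gamma|$. Hence, for small $c_\eta$ and large $T$,
\[
 |e^{-w\Psi}|\le\exp\big(\Ima w\,\Ima\Psi+|\Rea w||\Psi|\big)\le e^{-c\eta T|\gamma|/8}
\]
on this support. Since $n_0$ depends only on $\eta$ and $X$, we may decrease $c_\eta$ so that \eqref{eq:mass} is at most $e^{c\eta T/16}$. Each sum over a cusp variable $n_i$ contributes a factor $\sum_{n\ge0}(n+1)^{-c\eta T/8}\le2$, and there are at most $C^m$ sequences of types. So the $m$-th term of $\Sigma$ is at most $(Ce^{-c\eta T/16})^m$. Thus the series defines a holomorphic function on $\mc W$.

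The zeros of $F_0$ are the points $-j\xi+2\pi ik/L$ with $j\ge0$ and $k\in\Z$. Only $O(T^2)$ of them are relevant. The projections to the two axes of the discs of radius $T^{-3}$ around them have measure $O(1/T)$. So there is a rectangle with boundary in $\mc W$ whose left side has real part in $(-B,-B/2)$, whose right side has real part $9/2$, and whose horizontal sides lie above and below $T$ at distances in $(\nu T/2,\nu T)$.

The identity \eqref{eq:factor} holds near the right side, and therefore along the whole boundary. Since $\Sigma$ is single-valued there, the argument principle shows that $F$ and $F_0$ have equally many zeros in the rectangle. For $F_0$ this number is at least $c\nu BT$.
\end{proof}

\subsection{Proof of Theorem B}
Fix $\eps\in(0,1)$. By Fubini's theorem in polar coordinates, it suffices to prove the claims for almost every point of each stretch line. Let $\eta\in(0,\eps_0)$, and put
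\begin{gather*}
 A:=\min(\eps T^\alpha/12,\ c_\eta T),\qquad M:=1+8/A,\\
 Q:=\{-2A\le\Rea w\le4,\ |\Ima w-T|\le T/2\},\\
 h(w):=\Rea\Big(1+\frac wA+16M\,\frac{(w-iT)^2}{T^2}\Big).
\end{gather*}
Since $A\le T/20$, we have $16M(\Rea w)^2/T^2\le|\Rea w|/(4A)$ on $Q$ for large $T$. Thus $h\le M$ on $Q$, and $h<0$ on the left side and on the horizontal sides. On the right side $F$ has no zeros, by Proposition~\ref{prop:lattice}(i).

Let $\nu\ge1/\log T$ with $17M\nu^2<1$. Proposition~\ref{prop:lattice}(ii) with $B=\nu^2A$ provides at least $c\nu^3AT$ zeros of $F(\cdot,1+i\eta)$ at which $h\ge1-17M\nu^2$. For real $\xi\in\overline D$, each zero $w\in Q$ gives a resonance $s=w/\xi$ with $T/3\le\Ima s\le3T$ and $\Rea s>-4A\ge-\eps(\Ima s)^\alpha$. Hence Lemma~\ref{lem:sub} shows that the set
\begin{equation}\label{eq:bad}
 \big\{\xi\in(1-\eps_0,1+\eps_0)\ \big|\ N_{X(\xi)}^{\alpha,\eps}(3T)\le c\beta\nu^3AT/2\big\},\qquad\beta:=\frac1M-17\nu^2,
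\end{equation}
has harmonic measure at most $\omega_\beta$ in $D$ at $1+i\eta$.

To prove the first claim, suppose that $N_{X(\xi)}^{\alpha,\eps}(T)=o(T^{1+\alpha})$ on a set $E$ of positive measure. As before, we may assume that this is uniform on $E$ and that $1$ is a density point of $E$. For every $\eta$ we have $M\le M_0:=1+96/\eps$ once $T$ is large. With $\nu:=(34M_0)^{-1/2}$ this gives $\beta\ge\beta_0:=1/(2M_0)$, independently of $\eta$. Choose $\eta$ so small that the harmonic measure of $E$ in $D$ at $1+i\eta$ exceeds $\omega_{\beta_0}$. For large $T$, the set \eqref{eq:bad} contains $E\cap(1-\eps_0,1+\eps_0)$. This is a contradiction.

For the second claim let $\alpha>0$, fix $\eta$, and take $\nu=1/\log T$. Then $\omega_\beta\le2(1-\beta)\ll(\log T)^{-2}$, which is summable over $T=2^j$. On the diameter of $D$, harmonic measure and Lebesgue measure have the same null sets. By the Borel--Cantelli lemma, almost every $\xi$ lies in only finitely many of the sets \eqref{eq:bad} with $T=2^j$. The claim follows because $N^{\alpha,\eps}_{X(\xi)}$ is non-decreasing.\qed

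\section{Some open questions}

We expect that Theorems~A and~B hold for every surface, and with $\liminf$ in place of $\limsup$. Our argument cannot show this, since a subharmonic function may be very small on a thin set. No specific value of $\lambda>2$ is known to us for which $G(X_\lambda)\ge1/4$.

The damping removes all of the chaotic part of the dynamics, which is why $\delta$ does not appear in our bounds. Lemma~\ref{lem:sub} needs zeros at only one complex parameter. To approach the fractal Weyl law or the value $\delta/2$ in this way, one would have to locate zeros under a damping which leaves a subsystem of positive entropy intact. We do not know whether this is possible within Teichm\"uller space.

\end{document}
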